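# The monodromy of the boundary Casimir connection for all split symmetric pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodish and Kalmykov conjectured that the monodromy of the boundary Casimir connection of a split symmetric pair $\mathfrak k\subset\mathfrak g$ is given by the $\iota$quantum Weyl group. Bodish and Motorin proved this for $\mathfrak{so}_m\subset\mathfrak{sl}_m$ and generic parameter. We prove it for every semisimple $\mathfrak g$ and every $q$ that is not a root of unity, and extend it to non-integrable modules such as spin modules. We construct the action of the $\iota$quantum group directly from the connection. The $\iota$Serre relations follow from a pentagon identity for an auxiliary Fuchsian system.

## 1. Introduction

### 1.1. Previous results

Toledano Laredo [TL] identified the monodromy of the Casimir connection of a semisimple Lie algebra with Lusztig's quantum Weyl group action. Appel and Toledano Laredo [ATL] treated symmetrizable Kac–Moody algebras.

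Bodish and Kalmykov introduced a boundary Casimir connection for split symmetric pairs and conjectured the analogous statement [BK, Conjecture 8.10]. In the formulation of [BM, Conjecture 1.1], its monodromy should be given by the $\iota$quantum Weyl group operators of Wang and Zhang [WZ].

To our knowledge, the best previous result is that of Bodish and Motorin [BM, Theorem 7.1]. It proves the conjecture for $\mathfrak{so}_m\subset\mathfrak{sl}_m$, integrable modules and generic parameter. Their proof uses spin Howe duality and is specific to that pair.

### 1.2. The connection

All modules are finite-dimensional over $\mathbb C$, and $\mathbf i=\sqrt{-1}$. Let $\mathfrak g$ be semisimple, with Cartan subalgebra $\mathfrak h$, roots $\Delta\supset\Delta_+$, simple roots $\alpha_i$, weight lattice $\Lambda$ and Weyl group $W$. Put $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$.

Normalize the invariant form so that $d_\alpha=(\alpha,\alpha)/2$ equals $1$ on short roots. Using the Killing form instead only rescales the parameter $h$ below on each simple factor.

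Fix a Chevalley basis $\{x_\alpha\}$, with $e_i=x_{\alpha_i}$ and $f_i=x_{-\alpha_i}$. Put
$$b_\alpha=x_{-\alpha}-x_\alpha,\qquad c_\alpha=d_\alpha b_\alpha^2,\qquad c=\sum_{\alpha\in\Delta_+}c_\alpha .$$
We abbreviate a subscript $\alpha_i$ to $i$. The $b_\alpha$ span the fixed subalgebra $\mathfrak k$ of the Chevalley involution, and the $b_i$ generate it. Let $K$ be the corresponding connected reductive subgroup of the simply connected group of $\mathfrak g$.

For a $\mathfrak k$-module $M$, the *boundary Casimir connection* on $\mathfrak h^{\rm reg}\times M$ is
$$\nabla=d-h\kappa,\qquad \kappa=\sum_{\alpha\in\Delta_+}c_\alpha\,d\log\alpha,\qquad h\in\mathbb C .$$
It is flat [BK, Theorem 8.7].

Let $\mathcal C$ be the open real fundamental chamber, let $\mathcal C_i$ be its open wall $\alpha_i=0$, and fix $x_0\in\mathcal C$. Put $\tilde s_i=\exp(\frac\pi2b_i)$. The monodromy representation of the braid group $\mathrm{Br}_W$ is
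$$\mathrm{Mon}_h(\sigma_i)=\tilde s_i\,\mathcal P(\gamma_i).$$
Here $\mathcal P$ is parallel transport, and $\gamma_i$ is the positive half-turn from $x_0$ to $s_ix_0$ in the line $x_0+\mathbb C\alpha_i^\vee$.

We call $M$ *integrable* if it comes from a representation of $K$. We call it *rational* if every $\mathbf ib_i$ is diagonalizable with rational eigenvalues. Since $\exp(2\pi b_i)=1$ in $K$, integrable modules are rational, with integer eigenvalues. If $\mathfrak k$ is semisimple, then $\pi_1(K)$ is finite and every module is rational.

### 1.3. The $\iota$quantum group

Put
$$q=e^{2\pi\mathbf ih},\qquad q_i^x=e^{2\pi\mathbf ihd_ix},\qquad [x]_i=\frac{\sin(2\pi hd_ix)}{\sin(2\pi hd_i)} .$$
Thus $q$ is a root of unity exactly when $h\in\mathbb Q$.

For $i\ne j$ let $a=-a_{ij}$. Let $\epsilon=1$ if $a$ is even and $\epsilon=0$ otherwise. Define
$$\Sigma_{ij}(x,y)=(x-y)^\epsilon\prod_{\substack{0<l\le a\\ l\equiv a\ (2)}}\bigl(x^2-(q_i^l+q_i^{-l})xy+y^2-[l]_i^2\bigr)=\sum_{m,n}\Sigma_{ij}^{mn}x^my^n .$$
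The algebra $U_q^\iota$ has generators $B_i$ and relations
$$\sum_{m,n}\Sigma_{ij}^{mn}B_i^mB_jB_i^n=0\qquad(i\neq j).\tag{1}$$
These are the $\iota$Serre relations of [Le, CLW] for $\varsigma_i=q_i^{-1}$, written in factored form. Their top-degree parts are the quantum Serre relations. For $h\notin\mathbb Q$ they present the coideal subalgebra of $U_q(\mathfrak g)$ generated by $B_i=F_i+q_i^{-1}E_iK_i^{-1}$.

Let $g_{i,n}(x)=\prod_{k=0}^n(x-[n-2k]_i)$, with $g_{i,-1}=1$, and suppose $h\notin\mathbb Q$. As in [WZ, BM], a $U^\iota_q$-module is *integrable* if:

- it is graded by $\Lambda/2\Lambda$, with $B_i$ of degree $\alpha_i$;
- for each $i$, every vector of degree $\lambda$ is killed by $g_{i,n}(B_i)$ for some $n\equiv\langle\lambda,\alpha_i^\vee\rangle\pmod 2$.

On vectors of degree $\lambda$, the $\iota$quantum Weyl group generator is
$${}^\iota T_i=\sum_{\substack{k\ge0\\ k\equiv\langle\lambda,\alpha_i^\vee\rangle\ (2)}}(-q_i)^{-k/2}B_i^{(k)},\qquad B_i^{(0)}=1,\quad B_i^{(k)}=\frac{B_i\,g_{i,k-2}(B_i)}{[k]_i!}\ \ (k\ge1).$$
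We take $(-q_i)^{1/2}=\mathbf iq_i^{1/2}$ and the classical limit $B_i\mapsto\mathbf ib_i$. The automorphism $B_i\mapsto-B_i$ changes both signs at once.

By [BM, Proposition 6.2], applied with $Q=q_i^{-1}$,
$${}^\iota T_i\ \text{ acts on the $[n]_i$-eigenspace of $B_i$ by }\ e^{-\pi\mathbf in/2}\,q_i^{-n^2/2}.\tag{2}$$
For $h\notin\mathbb Q$ the map $n\mapsto[n]_i$ is injective on $\mathbb Q$. We therefore use (2) to define ${}^\iota T_i$ whenever $B_i$ is diagonalizable with eigenvalues $[n]_i$, $n\in\mathbb Q$.

A *deformation* of a $\mathfrak k$-module $M$ is a family $\rho_h$ of $U_q^\iota$-module structures on $M$, holomorphic for $h$ in a connected open neighbourhood of $0$, such that:

- $\rho_0(B_i)=\mathbf ib_i$;
- for some finite set $\mathcal N\subset\mathbb Q$, we have $\prod_{n\in\mathcal N}(\rho_h(B_i)-[n]_i)=0$ for all $i$ and all $h$ near $0$.

The second condition is automatic if $\rho_h$ is integrable for all irrational $h$, since one set $\mathcal N$ then works for uncountably many $h$.

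### 1.4. Results

Let $A$ be the image of $U(\mathfrak k)$ in $\operatorname{End}M$. Call $h$ *admissible* for $M$ if $h=0$, or if for every $i$ we have $q_i^2\neq1$ and $h\operatorname{ad}c_i$ has no nonzero integer eigenvalue on $A$. The non-admissible values form a closed discrete set. If $M$ is rational, every $h\notin\mathbb Q$ is admissible.

**Theorem A.** *Let $\mathfrak g$ be semisimple, let $M$ be any $\mathfrak k$-module, and let $h$ be admissible. For each $i$ there is a unique $A$-valued solution $\beta_i$ of $d\beta=h[\kappa,\beta]$ on $\mathcal C$ that extends holomorphically across $\mathcal C_i$ and equals $b_i$ there. Put $N_i=\mathbf i\beta_i(x_0)$. Then $N_i$ is conjugate to $\mathbf ib_i$ and holomorphic in $h$, and:*

1. *$B_i\mapsto[N_i]_i$ makes $M$ into a $U_q^\iota$-module $M_h$;*
2. *$\mathrm{Mon}_h(\sigma_i)=e^{-\pi\mathbf iN_i/2}\,q_i^{-N_i^2/2}$.*

**Theorem B.** *Let $\mathfrak g$ be semisimple and $h\in\mathbb C\setminus\mathbb Q$.*

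1. *The functor $M\mapsto M_h$ is an equivalence from integrable $\mathfrak k$-modules to integrable $U_q^\iota$-modules. It sends the restriction of the simple $\mathfrak g$-module $V(\lambda)$ to the restriction of the simple $U_q(\mathfrak g)$-module $V_q(\lambda)$.*
2. *Let $M$ be integrable, or more generally rational and semisimple. Then $\mathrm{Mon}_h(\sigma_i)={}^\iota T_i$ on $M_h$ for all $i$.*
3. *For such $M$, every deformation $\rho$ of $M$ whose domain contains $h$ satisfies $\rho_h\cong M_h$. Hence $\mathrm{Mon}_h$ is isomorphic to the $\iota$quantum Weyl group representation on $\rho_h$.*

Theorem B proves the Bodish–Kalmykov conjecture in all types. It also strengthens [BM] for $\mathfrak{so}_m$: "generic" becomes "$q$ is not a root of unity", and spin modules are included. The latter gives a partial answer to [BM, Question 1.3]. We do not treat the nonclassical modules mentioned there, which have no limit at $h=0$.

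### 1.5. Method and credit

The main step is to show that $[N_j]_j$ shifts the eigenvalues of $N_i$ only by $a,a-2,\dots,-a$. Reading Serre-type relations as such a band condition is familiar from tridiagonal pairs [Te].

Our auxiliary connection is a Laplace transform of an irregular system of the kind whose Stokes matrices were studied by Xu [Xu]. Its shape is that of a middle convolution [Ha]. The idea that Stokes data carry quantum group structures is due to Boalch [Bo] and Toledano Laredo–Xu [TLX]. The pentagon argument follows Drinfeld [Dr] and De Concini–Procesi [DP]. The presentation of $V_q(\lambda)$ in §5.3 is due to Watanabe [Wa] over $\mathbb Q(q)$. We prove the versions of these tools that we need.

## 2. Preliminaries

### 2.1. Facts about $\mathfrak k$

For a subspace $U\subset\mathfrak h^*$, the $b_\alpha$ with $\alpha\in\Delta_+\cap U$ form an orthogonal basis of a subalgebra $\mathfrak k_U$, and $(b_\alpha,b_\alpha)=-2/d_\alpha$. So
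$$c_U=\sum_{\alpha\in\Delta_+\cap U}c_\alpha\quad\text{commutes with }\mathfrak k_U,\tag{3}$$
being $-2$ times its Casimir element. In particular $c$ is central in $U(\mathfrak k)$.

In $K$, the element $\tilde s_i$ is the usual Tits lift of $s_i$, and $m_i:=\tilde s_i^2=\alpha_i^\vee(-1)$. Therefore, on any $\mathfrak k$-module,
$$\tilde s_ic_\alpha\tilde s_i^{-1}=c_{s_i\alpha},\qquad m_ib_\alpha m_i^{-1}=(-1)^{\langle\alpha,\alpha_i^\vee\rangle}b_\alpha.\tag{4}$$

The $\tilde s_i$ satisfy the braid relations on non-integrable modules too. Indeed, write a braid relation as $\tilde w\tilde s_j=\tilde s_k\tilde w$, where $w\alpha_j=\alpha_k$. It is a standard property of Tits lifts that $\operatorname{Ad}\tilde w$ sends $e_j,f_j$ to $e_k,f_k$. So $\tilde wb_j\tilde w^{-1}=b_k$, and we exponentiate. Thus $\mathrm{Mon}_h$ is defined for every $M$.

Put
$$\chi_a(x)=\prod_{k=0}^a(x-a+2k).$$
In the $i$-th copy of $\mathfrak{sl}_2$, the element $\mathbf ib_i$ is conjugate to $\alpha_i^\vee$. So $\chi_a(\pm\mathbf ib_i)$ kills the simple module of dimension $a+1$.

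At $q=1$, relation (1) reads $\chi_a(\operatorname{ad}B_i)B_j=0$. It holds for $B_i=\mathbf ib_i$, because $e_j$ and $f_j$ each lie in such a module. The Lie algebra with these relations, filtered by bracket length, has associated graded a quotient of $\mathfrak n_-$ by Serre's theorem. Its dimension is thus at most $\dim\mathfrak k$. We recover Berman's presentation [Be]:
$$U_1^\iota\cong U(\mathfrak k),\qquad B_i\mapsto\mathbf ib_i.\tag{5}$$

### 2.2. Regular singularities

**Lemma 1.** *Let $d-R\,dt/t-\eta$ be a flat connection near a point of $\{t=0\}$, in coordinates $(t,y)$. Suppose that $\eta$ is holomorphic and that $R$ is constant with no positive integer eigenvalue. Let $\phi_0(y)$ take values in $\ker R$ and be flat for $d-\eta|_{t=0}$. Then there is a unique holomorphic flat section $\phi$ with $\phi(0,y)=\phi_0(y)$. It depends holomorphically on any additional parameters.*

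*Proof.* Write $\phi=\sum\phi_k(y)t^k$. The equation in $t$ expresses $(k-R)\phi_k$ in terms of $\phi_0,\dots,\phi_{k-1}$, so it has a unique formal solution. Since $\|(k-R)^{-1}\|=O(1/k)$, the usual majorant argument gives convergence, locally uniformly in all parameters. By flatness, each covariant $y$-derivative of $\phi$ solves the same equation in $t$. It vanishes at $t=0$, so it is zero. ∎

Let $\theta$ be a matrix-valued meromorphic one-form in $z$, defined near $[0,1]$. Suppose its only poles are simple poles at $0$ and $1$, with residues $R^0$ and $R^1$. For small $h$, Lemma 1 gives unique solutions of $dG=h\theta G$ on $(0,1)$ of the form
$$G_0=H_0(z)\,z^{hR^0},\qquad G_1=H_1(z)\,(1-z)^{hR^1},$$
where $H_k$ is holomorphic at $z=k$ and $H_k(k)=1$. Put $\Phi(\theta)=G_1^{-1}G_0$. Uniqueness gives the following, for small $h$.

- **(F1)** If a constant linear map $g$ satisfies $g\theta=\theta'g$, then $g\Phi(\theta)=\Phi(\theta')g$.
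- **(F2)** Adding a scalar form to $\theta$ multiplies $\Phi(\theta)$ by a nonzero scalar.
- **(F3)** If $R^kv=0$, then $G_kv$ is the unique solution holomorphic at $z=k$ with value $v$ there.

## 3. The operators $\beta_i$ and the monodromy

In this section we prove all of Theorem A except part 1.

Group the positive roots other than $\alpha_i$ according to the plane $U$ that they span with $\alpha_i$. Roots in one group have proportional restrictions to $\ker\alpha_i$. Choosing one root $\alpha_U$ in each group gives
$$(\kappa-c_i\,d\log\alpha_i)|_{\ker\alpha_i}=\sum_U(c_U-c_i)\,d\log\alpha_U .$$
By (3) this form commutes with $b_i$, and so does $c_i$.

Apply Lemma 1 to the connection $d-h\operatorname{ad}\kappa$ on $A$, with $\phi_0=b_i$. It gives $\beta_i$ near each point of $\mathcal C_i$. These germs agree along the connected set $\mathcal C_i$ and extend to the simply connected set $\mathcal C$. This proves existence, uniqueness and holomorphy in $h$.

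Parametrize the line $x_0+\mathbb C\alpha_i^\vee$ by $t=\alpha_i(x)$, and let $t_0=\alpha_i(x_0)$. Every other positive root is a real affine function of $t$ that is positive at $t=\pm t_0$. So $t=0$ lies in $\mathcal C_i$ and is the only singular point in the disc $|t|\le t_0$.

By Lemma 1, $\nabla$ has a unique fundamental solution $H(t)t^{hc_i}$ on this disc with $H$ holomorphic, $A$-valued, and $H(0)=1$. Uniqueness and (4) give
$$\beta_i=H(t)b_iH(t)^{-1},\qquad \tilde s_iH(-t)\tilde s_i^{-1}=H(t).$$
Therefore
$$\mathrm{Mon}_h(\sigma_i)=\tilde s_iH(-t_0)e^{\pi\mathbf ihc_i}H(t_0)^{-1}=H(t_0)\exp\Bigl(\frac\pi2b_i+\pi\mathbf ihd_ib_i^2\Bigr)H(t_0)^{-1}.$$
Substituting $\beta_i(x_0)=-\mathbf iN_i$ gives Theorem A(2).

By (4), each $m_k$ is a constant flat section of $d-h\operatorname{ad}\kappa$. So uniqueness also gives
$$\exp(\pi\beta_i)=m_i,\qquad m_k\beta_im_k^{-1}=(-1)^{a_{ki}}\beta_i.\tag{6}$$

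## 4. The $\iota$Serre relations

Fix $i\ne j$ and put $a=-a_{ij}$.

**Proposition 2.** *For admissible $h$, we have*
$$Y:=\chi_a(\mathbf i\operatorname{ad}\beta_i)\bigl(\sinh(2\pi hd_j\beta_j)\bigr)=0\quad\text{on }\mathcal C .$$

*Proof of Theorem A(1), assuming Proposition 2.* The case $h=0$ is (5). For $h\ne0$, the proposition says that $\chi_a(\operatorname{ad}N_i)[N_j]_j=0$.

The identities $[y+l]_i+[y-l]_i=(q_i^l+q_i^{-l})[y]_i$ and $[y+l]_i[y-l]_i=[y]_i^2-[l]_i^2$ give
$$\Sigma_{ij}([x]_i,[y]_i)=\prod_{k=0}^a\bigl([x]_i-[y+a-2k]_i\bigr).$$
The right side is $\chi_a(x-y)$ times an entire function of $(x,y)$. Substitute for $x$ and $y$ the commuting operators of left and right multiplication by $N_i$, and apply the result to $[N_j]_j$. This gives (1). ∎

The rest of this section proves Proposition 2. The function $Y$ is holomorphic in $h$ on the connected set of admissible values, so **we assume that $h$ is small**. Also, $Y$ is a flat section of $d-h\operatorname{ad}\kappa$, so it suffices to show that it vanishes at one point. The normalization of the invariant form plays no role in the argument.

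### 4.1. Reduction to rank two

Let $U$ be the span of $\alpha_i$ and $\alpha_j$, and let $\mathfrak g_U$ be the corresponding semisimple subalgebra of rank two. Define $x(\varepsilon,z)\in\mathfrak h$ by
$$\alpha_j=\varepsilon z,\qquad \alpha_i=\varepsilon(1-z),\qquad \alpha_k=1\quad(k\ne i,j).$$

The equation in $z$ obtained from $d-h\operatorname{ad}\kappa$ is holomorphic in $\varepsilon$ near $0$. At $\varepsilon=0$ it is the corresponding equation for $\mathfrak g_U$. The function $\beta_j$ is its holomorphic solution at $z=0$ with value $b_j$, and $\beta_i$ is its holomorphic solution at $z=1$ with value $b_i$.

By Lemma 1, $y(\varepsilon)=Y(x(\varepsilon,\frac12))$ extends holomorphically to $\varepsilon=0$, and $y(0)$ is a value of the function $Y$ for $\mathfrak g_U$. Moreover
$$\varepsilon\,y'=h\bigl(\operatorname{ad}c_U+O(\varepsilon)\bigr)y .$$
If $y(0)=0$, then $y=0$ by Lemma 1. So **we may assume that $\mathfrak g$ has rank two**.

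### 4.2. An auxiliary flat connection

Let $V$ be the simple $\mathfrak g$-module whose highest weight is the fundamental weight $\mu_0=\varpi_j$. Let $v_0$ be a highest weight vector, and put $v_1=f_jv_0$, of weight $\mu_1=\mu_0-\alpha_j$. Both weight spaces are one-dimensional, and
$$b_jv_0=v_1,\qquad b_jv_1=-v_0,\qquad b_iv_0=0 .$$

Say that the weight $\mu_0-m\alpha_j-n\alpha_i$ has *level* $m$. Each level of $V$ is stable under the $i$-th $\mathfrak{sl}_2$, and:

- level $0$ is $\mathbb Cv_0$;
- level $1$ is $L=\operatorname{span}\{f_i^nv_1:0\le n\le a\}$, which is simple of dimension $a+1$;
- every weight of level $m\ge2$ has $n\ge1$.

Put $\mathcal E=A\otimes V$. Let $P_\mu$ and $Q_m$ be the projections of $\mathcal E$ onto weight $\mu$ and level $m$ in the second factor.

The Lie algebra $\mathfrak k$ acts on $\mathcal E$ by $b\cdot(y\otimes v)=by\otimes v+y\otimes bv$. This commutes with right multiplication by $A$ on the first factor. Define $D_\alpha\xi=c_\alpha\cdot\xi-\xi c_\alpha$ and $D=\sum_{\alpha>0}D_\alpha$. Since $c$ is central,
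$$D_\alpha=\operatorname{ad}c_\alpha\otimes1+2d_\alpha\,b_\alpha\otimes b_\alpha+1\otimes c_\alpha,\qquad D=\sum_{\alpha>0}2d_\alpha\,b_\alpha\otimes b_\alpha+1\otimes c.\tag{7}$$
Here $b_\alpha$ acts on $A$ by left multiplication.

Let $\gamma$ be the diagonal matrix entry of $c$ at $v_0$, in a weight basis of $V$. The element $\tilde s_j$ commutes with $c$ and exchanges the weights $\mu_0$ and $\mu_1$. So $\gamma$ is also the diagonal entry of $c$ at $v_1$. Put $D'=D-\gamma$.

On $\mathfrak h\times\mathbb C\ni(x,\tau)$ put $\ell_\mu=\tau-\mu(x)$, and define
$$\omega=\sum_{\alpha>0}D_\alpha\,d\log\alpha-\sum_\mu P_\mu D'\,d\log\ell_\mu .$$

**Lemma 3.** *We have $\omega\wedge\omega=0$. Hence $d-h\omega$ is flat.*

*Proof.* Put $\hat\kappa=\sum D_\alpha\,d\log\alpha$, $Z=\tau-1\otimes x$ and $\eta=Z^{-1}dZ$. Then $\omega=\hat\kappa-\eta D'$.

The left and right actions on $\mathcal E$ commute. So flatness of $\nabla$ and centrality of $c$ give $\hat\kappa\wedge\hat\kappa=0$ and $[D',\hat\kappa]=0$. Therefore
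$$\omega\wedge\omega=\Theta D',\qquad \Theta=-\hat\kappa\wedge\eta-\eta\wedge\hat\kappa+\eta D'\wedge\eta .$$

The commutator $[Z,D_\alpha]$ is linear in $x$ and vanishes when $\alpha(x)=0$. So it equals $\alpha(x)$ times a constant operator. It follows that
$$dZ\wedge\hat\kappa+\hat\kappa\wedge dZ=0,\qquad [Z,\hat\kappa]=[dZ,D'].$$
Since $Z$ is diagonal, it commutes with $dZ$, and $dZ\wedge dZ=0$. Hence
$$Z\hat\kappa\wedge dZ=(\hat\kappa\wedge dZ)Z+dZ\,D'\wedge dZ,$$
and so
$$Z\Theta Z=-Z\hat\kappa\wedge dZ-(dZ\wedge\hat\kappa)Z+dZ\,D'\wedge dZ=-(\hat\kappa\wedge dZ+dZ\wedge\hat\kappa)Z=0.\qquad∎$$

### 4.3. The pentagon

Use the coordinates $p=-\ell_{\mu_0}$, $r=\ell_{\mu_1}$ and $t=\alpha_i$. Then $\alpha_j=p+r$, and
$$\ell_\mu=(m-1)p+mr+nt\qquad\text{for }\mu=\mu_0-m\alpha_j-n\alpha_i .$$
Thus the poles of $\omega$ lie along the linear forms
$$p,\quad r,\quad t,\quad p+r,\quad r+nt\ \ (1\le n\le a),$$
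and along forms whose three coefficients are all positive.

Restrict $\omega$ to the plane $p+r+t=1$, and blow up the two points $p=r=0$ and $r=t=0$. The triangle $p,r,t\ge0$ becomes a pentagon, with old edges $p,r,t$ and exceptional edges $pr,rt$. Near the closed pentagon, $\omega$ has logarithmic poles along the five edges and no other poles. Its residue $R_S$ along each edge $S$ is constant. In particular
$$R_p=-P_{\mu_0}D',\qquad R_r=-P_{\mu_1}D' .$$

Give each edge a normal coordinate $x_S$ and a parameter $z\in[0,1]$ as follows.

| edge $S$ | $x_S$ | $z$ | edge met at $z=0$ | edge met at $z=1$ |
|---|---|---|---|---|
| $p$ | $p$ | $t$ | $t$ | $pr$ |
| $pr$ | $p+r$ | $p/(p+r)$ | $p$ | $r$ |
| $r$ | $r$ | $p$ | $pr$ | $rt$ |
| $t$ | $t$ | $p$ | $p$ | $rt$ |
| $rt$ | $r+t$ | $t/(r+t)$ | $t$ | $r$ |

Put $\omega_S=(\omega-R_S\,d\log x_S)|_S$ and $\Phi_S=\Phi(\omega_S)$. Taking the residue of $\omega\wedge\omega=0$ along $S$ shows that $R_S$ commutes with $\omega_S$. Hence $R_S$ commutes with $\Phi_S$ and with the solutions $G_0,G_1$ of $\omega_S$.

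**Lemma 4.** $\ \Phi_r\Phi_{pr}\Phi_p=\Phi_{rt}\Phi_t$.

*Proof.* Choose coordinates $(y_1,y_2)$ at each corner $v$. Take $(p,t)$ at the corner $p\cap t$. Take $(x_e/x_S,\,x_S)$ where an old edge $e$ meets an exceptional edge $S$. The two residues $R_1,R_2$ at $v$ commute.

There is a fundamental solution
$$\Psi_v=H_v\,y_1^{hR_1}y_2^{hR_2}$$
of $d-h\omega$, with $H_v$ holomorphic at $v$ and $H_v(v)=1$. To construct it, apply Lemma 1 to the equation for $H_v$ on the edge $y_1=0$. The solution commutes with $R_1$, so Lemma 1 extends it in the transverse direction. Continue $\Psi_v$ to the interior of the pentagon, which is simply connected.

Now fix an edge $S$, and let $G$ be a solution of $dG=h\omega_SG$ that commutes with $R_S$. By Lemma 1 there is a unique solution $\Psi[G]=\hat H\,x_S^{hR_S}$ of $d-h\omega$ with $\hat H$ holomorphic along the open edge and $\hat H|_S=G$.

Let $v$ and $v'$ be the corners of $S$ at $z=0$ and $z=1$. Then $\Psi_v=\Psi[G_0]$ and $\Psi_{v'}=\Psi[G_1]$. This is clear at $p\cap t$. At a corner between an old edge $e$ and an exceptional edge $S'$, it follows from
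$$(x_e/x_{S'})^{hR_e}x_{S'}^{hR_{S'}}=x_{S'}^{h(R_{S'}-R_e)}x_e^{hR_e}.$$
Indeed, by the table, $x_e/x_{S'}$ restricts to $z$ or $1-z$ on $S'$, and $x_{S'}$ restricts to $z$ or $1-z$ on $e$.

Since $\Phi_S$ commutes with $R_S$, we get $\Psi_v=\Psi[G_1\Phi_S]=\Psi_{v'}\Phi_S$. So both sides of the lemma equal $\Psi_{r\cap rt}^{-1}\Psi_{p\cap t}$. ∎

We apply both sides of Lemma 4 to $w=1\otimes v_0$, and then apply $hR_r$.

### 4.4. The left side

Let $\theta^{\rm ad}$ be the restriction of $\operatorname{ad}\kappa$ to the segment $\alpha_j=z$, $\alpha_i=1-z$. Put $u=2hd_jb_j\in A$.

**Lemma 5.** *The vector $hR_r\Phi_r\Phi_{pr}\Phi_pw$ is a nonzero scalar multiple of $\bigl(\Phi(\theta^{\rm ad})\sinh\pi u\bigr)\otimes v_1$.*

*Proof. The edges $p$ and $r$.* On these edges $\tau=\nu(x)$, with $\nu=\mu_0$ and $\nu=\mu_1$ respectively. So
$$\omega_S=\sum_\alpha D_\alpha\,d\log\alpha-\sum_{\mu\ne\nu}P_\mu D'\,d\log(\nu-\mu).$$
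For $\mu\neq\nu$, the operator $P_\mu D_\alpha P_\nu$ vanishes unless $\nu-\mu$ is a multiple of $\alpha$. Hence
$$P_\mu\omega_SP_\nu=\sum_\alpha P_\mu D_\alpha P_\nu\bigl(d\log\alpha-d\log(\nu-\mu)\bigr)=0 .$$
Thus $\omega_S$ preserves $A\otimes V_\nu\cong A$. By (7), it acts there as $\operatorname{ad}\kappa$ plus a scalar form.

Now use (F1) and (F2). Since $\operatorname{ad}\kappa$ kills $1$, the vector $\Phi_pw$ is a nonzero multiple of $w$. On the edge $r$ we have $\alpha_j=z$ and $\alpha_i=1-z$. So $\Phi_r$ acts on $A\otimes v_1$ as a nonzero multiple of $\Phi(\theta^{\rm ad})$.

*The edge $pr$.* Here $\omega_{pr}=R_p\,d\log z+R_r\,d\log(1-z)$. This form preserves $\mathcal E_0=A\otimes v_0\oplus A\otimes v_1$.

The element $c_\alpha$ changes weights by $0$ or $\pm2\alpha$, so $c$ has no matrix entry between $v_0$ and $v_1$. By (7) and the choice of $\gamma$,
$$hR_p(y_0\otimes v_0+y_1\otimes v_1)=uy_1\otimes v_0,\qquad hR_r(y_0\otimes v_0+y_1\otimes v_1)=-uy_0\otimes v_1 .$$
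In particular $R_pw=0$. By (F3), $G_0w=\phi_0\otimes v_0+\phi_1\otimes v_1$ is holomorphic at $0$, with $\phi_0(0)=1$ and
$$z\phi_0'=u\phi_1,\qquad(1-z)\phi_1'=u\phi_0 .$$

Write $\phi_0=\sum\xi_kz^k$. These equations give $(k+1)^2\xi_{k+1}=(k^2+u^2)\xi_k$. By induction,
$$\sum_{k=0}^n\xi_k=\prod_{k=1}^n\Bigl(1+\frac{u^2}{k^2}\Bigr).$$
Euler's product formula and Abel's theorem give $u\phi_0(z)\to\pi^{-1}\sinh\pi u$ as $z\to1$.

On $\mathcal E_0$ we have $R_r^2=0$. So near $z=1$,
$$G_0w=\bigl(1+O(1-z)\bigr)\bigl(1+hR_r\log(1-z)\bigr)\Phi_{pr}w .$$
Apply $hR_r$ and let $z\to1$. This gives
$$hR_r\Phi_{pr}w=-\pi^{-1}\sinh(\pi u)\otimes v_1 .$$
The lemma follows because $R_r$ commutes with $\Phi_r$. ∎

### 4.5. The right side

Let $A_a\subset A$ be the kernel of $\chi_a(\mathbf i\operatorname{ad}b_i)$.

**Lemma 6.** *The vector $R_r\Phi_{rt}\Phi_tw$ lies in $A_a\otimes v_1$.*

*Proof. The edge $t$.* Put $\delta=\operatorname{ad}b_i\otimes1+1\otimes b_i$, so that $\delta\xi=b_i\cdot\xi-\xi b_i$. This operator kills $w$ and commutes with every $Q_m$. It commutes with $D'$ because $c$ is central.

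On the edge $t$, the roots other than $\alpha_i$ are constant, and $\ell_\mu=m-z$ for $\mu$ of level $m$. So
$$\omega_t=-\sum_mQ_mD'\,d\log(m-z),$$
which commutes with $\delta$. By (F1), $\delta\Phi_tw=0$.

Put $\Pi=Q_1D':\mathcal E\to A\otimes L$ and $w'=\Pi\Phi_tw$. Then $\delta w'=0$. Since $L$ is simple of dimension $a+1$,
$$\chi_a(\mathbf i\operatorname{ad}b_i\otimes1)\,w'=\chi_a(-1\otimes\mathbf ib_i)\,w'=0 .$$
That is, $w'\in A_a\otimes L$.

*The edge $rt$.* Write $P^n=P_{\mu_1-n\alpha_i}$. Then
$$\omega_{rt}=D_i\,d\log z-\sum_{n=0}^aP^nD'\,d\log(1-z+nz).$$
The operator $D_i$ commutes with $Q_1$ and $D'$, and $P^nD'=P^n\Pi$. Hence $\Pi\omega_{rt}=\bar\omega\,\Pi$, where $\bar\omega$ is the form on $A\otimes L$ given by
$$\bar\omega=D_i\,d\log z-\sum_{n=0}^a\bar DP^n\,d\log(1-z+nz),\qquad\bar D=Q_1D'|_{A\otimes L}.$$

For a positive root $\alpha\ne\alpha_i$, both $x_\alpha$ and $x_{-\alpha}$ change the level. So (7) gives
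$$\bar D=2d_i\,b_i\otimes b_i+1\otimes c'\qquad\text{for some }c'\in\operatorname{End}L .$$
Consequently $\bar D$, $D_i$ and the $P^n$ all commute with $\operatorname{ad}b_i\otimes1$. By (F1), $\Phi(\bar\omega)$ preserves $A_a\otimes L$. Using (F1) once more,
$$R_r\Phi_{rt}\Phi_tw=-P_{\mu_1}\Pi\Phi_{rt}\Phi_tw=-P_{\mu_1}\Phi(\bar\omega)w'\in A_a\otimes v_1.\qquad∎$$

### 4.6. Proof of Proposition 2

Lemmas 4, 5 and 6 give
$$\chi_a(\mathbf i\operatorname{ad}b_i)\bigl(\Phi(\theta^{\rm ad})\sinh\pi u\bigr)=0.\tag{8}$$
Let $G_0,G_1$ be the normalized solutions for $\theta^{\rm ad}$. By (F3),
$$G_1b_i=\beta_i,\qquad G_1\Phi(\theta^{\rm ad})\sinh\pi u=G_0\sinh\pi u=\sinh(2\pi hd_j\beta_j).$$
Also $G_1(z)$ is an algebra automorphism of $A$, since it is conjugation by the corresponding solution for $\kappa$. Applying $G_1(z)$ to (8) gives $Y=0$ on the segment. This proves Proposition 2 and completes the proof of Theorem A. ∎

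## 5. Proof of Theorem B

Let $h\notin\mathbb Q$, and let $M,M'$ be rational. The element $\beta_i$ for $M\oplus M'$ lies in the image of $U(\mathfrak k)$. By uniqueness, it restricts to the elements $\beta_i$ for $M$ and $M'$. So every $\mathfrak k$-map $M\to M'$ intertwines the $\beta_i$, and $M\mapsto M_h$ is a functor.

### 5.1. Submodules

The next proof uses the classical Fuchs relation for the exponents of a subsystem.

**Proposition 7.** *Let $M$ be rational and $h\notin\mathbb Q$. Then the image of $U_q^\iota$ in $\operatorname{End}M_h$ is $A$. Consequently $M$ and $M_h$ have the same submodules, and the functor $M\mapsto M_h$ is fully faithful on rational modules.*

*Proof.* We first show that every submodule $M'\subset M_h$ is stable under $\mathfrak k$.

Since $n\mapsto[n]_i$ is injective on $\mathbb Q$, the operator $N_i$ is a polynomial in $[N_i]_i$. So $M'$ is stable under the $N_i$. By Theorem A(2) it is stable under $\mathrm{Mon}_h$. By (6) it is stable under the group $\Gamma$ generated by the $m_i$.

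By (4) we have $m_i\tilde s_jm_i^{-1}=\tilde s_j^{\pm1}$, so each $\tilde s_j$ normalizes $\Gamma$. The pure braid group is the normal closure of the $\sigma_i^2$, so it maps into $\Gamma$ under $\sigma_i\mapsto\tilde s_i$. Thus, on pure braids, $\mathrm{Mon}_h$ differs from parallel transport by elements of $\Gamma$. It follows that $M'$ is stable under parallel transport along all loops in $\mathfrak h^{\rm reg}$ based at $x_0$.

Every $c_\alpha$ is conjugate to some $c_i$, so it has rational eigenvalues. The central element $c$ acts on each simple subquotient of $M$ by a scalar. Taking traces shows that this scalar is also rational.

On a generic affine line through $x_0$, with coordinate $\zeta$, flat sections satisfy
$$\phi'=h\sum_\alpha\frac{c_\alpha}{\zeta-\zeta_\alpha}\,\phi,$$
with distinct $\zeta_\alpha$. Let $\phi_1,\dots,\phi_k$ be solutions whose values at $x_0$ form a basis of $M'$. Their wedge product solves a Fuchsian system on $\bigwedge^kM$ and is multiplied by a scalar along each loop. Hence
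$$\phi_1\wedge\dots\wedge\phi_k=\psi(\zeta)\prod_\alpha(\zeta-\zeta_\alpha)^{\nu_\alpha},$$
where $\psi$ is a nowhere vanishing vector-valued polynomial.

Let $c_\alpha$ and $c$ act on $\bigwedge^kM$ as derivations. Comparing leading terms shows that $\nu_\alpha$ is an eigenvalue of $hc_\alpha$, and that $\deg\psi+\sum\nu_\alpha$ is an eigenvalue of $hc$. Therefore
$$\deg\psi\in h\mathbb Q\cap\mathbb Z=\{0\}.$$

So the parallel transport of $M'$ is constant along generic lines through $x_0$. By continuity it is constant on $\mathcal C$. Since $\beta_i$ is flat, $\beta_i(x)$ preserves $M'$ for every $x\in\mathcal C$. Letting $x$ tend to $\mathcal C_i$ gives $b_iM'\subset M'$.

Now apply this to the left regular module $A$, which is rational. The subalgebra generated by the $[N_i]_i$ is a $U_q^\iota$-submodule. It is therefore a left ideal containing $1$, so it equals $A$. Full faithfulness follows by applying the statement about submodules to graphs of linear maps. ∎

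### 5.2. Uniqueness of deformations

We prove Theorem B(3). Let $M$ be rational and semisimple, and let $\rho$ be a deformation of $M$. By Theorem A, $\rho'_h(B_i)=[N_i]_i$ is also a deformation. Choose one finite set $\mathcal N$ that works for both.

*Step 1: $\rho$ and $\rho'$ are conjugate over $\mathbb C[[h]]$.* Suppose that, after conjugation,
$$\rho(B_i)-\rho'(B_i)\equiv h^k\xi_i\pmod{h^{k+1}}$$
for some $k\ge1$. Subtract the relations (1) for the two families. This shows that $B_i\mapsto\mathbf ib_i+\varepsilon\xi_i$ is a representation of $U_1^\iota$ over $\mathbb C[\varepsilon]/(\varepsilon^2)$. By (5), it defines a $1$-cocycle $\mathfrak k\to\operatorname{End}M$.

The module $\operatorname{End}M$ is semisimple. The first cohomology of a reductive Lie algebra with coefficients in a nontrivial simple module vanishes. So, after conjugating by an element $1+h^kg$, we may assume that every $\xi_i$ commutes with $\mathfrak k$.

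Now subtract the relations $\prod_{n\in\mathcal N}(B_i-[n]_i)=0$ for the two families. This gives $f'(\mathbf ib_i)\xi_i=0$, where $f(x)=\prod_{n\in\mathcal N}(x-n)$. The polynomial $f$ has simple roots and kills $\mathbf ib_i$, so $f'(\mathbf ib_i)$ is invertible. Hence $\xi_i=0$. Induction on $k$ completes Step 1.

*Step 2: specialization.* By Step 1, every word in the $B_i$ has the same trace under $\rho$ and $\rho'$, as a power series in $h$. Also, any $\dim A+1$ words have linearly dependent images under $\rho$, because $\rho'$ takes values in $A$.

Both statements say that certain holomorphic functions of $h$ vanish. They therefore hold at every admissible $h$ in the domain of $\rho$, and in particular at every $h\notin\mathbb Q$ in that domain.

Fix such an $h$. By Proposition 7, $M_h$ is semisimple with image algebra $A$. Equality of traces shows that $M_h$ is the semisimplification of $\rho_h$. So the image algebra of $\rho_h$ surjects onto $A$. Its dimension is at most $\dim A$, so it is isomorphic to the semisimple algebra $A$. Thus $\rho_h$ is semisimple, and $\rho_h\cong M_h$. ∎

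### 5.3. End of the proof

Part 2 of Theorem B follows by comparing Theorem A(2) with (2). It remains to prove part 1.

*The module $M_h$ is integrable if $M$ is.* The $m_i$ are commuting involutions on $M$. They define a $\Lambda/2\Lambda$-grading, with $m_i$ acting in degree $\lambda$ by $(-1)^{\langle\lambda,\alpha_i^\vee\rangle}$. By (6), and because $[x]_i$ is odd in $x$, the operator $[N_i]_i$ has degree $\alpha_i$. Also $e^{-\pi\mathbf iN_i}=m_i$. So $N_i$ is diagonalizable in degree $\lambda$, with integer eigenvalues congruent to $\langle\lambda,\alpha_i^\vee\rangle$ modulo $2$. This is the required condition.

*We have $V(\lambda)_h\cong V_q(\lambda)$.* Put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. We use two standard facts.

- Lusztig's lattice gives matrices for $E_i,F_i,K_i^{\pm1}$ whose entries are Laurent polynomials in $q$. They specialize to $V(\lambda)$ at $q=1$. When $q$ is not a root of unity they specialize to $V_q(\lambda)\cong U_q^-/\sum_iU_q^-F_i^{\lambda_i+1}$ [Ja, 5.15 and 6.26].
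- On the simple type 1 module of dimension $n+1$ over $U_{q_i}(\mathfrak{sl}_2)$, the element $F_i+q_i^{-1}E_iK_i^{-1}$ has characteristic polynomial $g_{i,n}$ [Ko, BW].

Conjugate these matrices by the operator that acts on the weight $\lambda-\sum n_i\alpha_i$ by $\mathbf i^{\sum n_i}$. At $q=1$ this sends $f_i+e_i$ to $\mathbf ib_i$. We obtain a deformation of $V(\lambda)|_{\mathfrak k}$ defined for all $h\in\mathbb C$, and §5.2 applies.

*The functor is essentially surjective.* Let
$$X(\lambda)=U_q^\iota\Big/\sum_iU_q^\iota\,g_{i,\lambda_i}(B_i),$$
filtered by word length. The top-degree parts of (1) are the quantum Serre relations. So $\operatorname{gr}X(\lambda)$ is a quotient of $U_q^-/\sum_iU_q^-F_i^{\lambda_i+1}$, and $\dim X(\lambda)\le\dim V_q(\lambda)$.

The highest weight vector of $V_q(\lambda)$ is killed by every $g_{i,\lambda_i}(B_i)$. It generates $V_q(\lambda)$ over $U_q^\iota$, by induction on depth, because $B_i-F_i$ raises weights. Hence $X(\lambda)\cong V_q(\lambda)$.

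Every homogeneous vector of an integrable module is killed by all the $g_{i,\lambda_i}(B_i)$ for some dominant $\lambda$. So every integrable module is a quotient of a finite direct sum of modules $V_q(\lambda)\cong V(\lambda)_h$. By Proposition 7, the kernel is a $\mathfrak k$-submodule, hence a $K$-submodule. The quotient is therefore $M_h$ for an integrable $M$.

The functor is fully faithful by Proposition 7, so it is an equivalence. This completes the proof of Theorem B. ∎

**Remark (roots of unity).** The $\iota$divided powers occurring in ${}^\iota T_i^{\pm1}$ preserve Lusztig's lattice in $V_q(\lambda)$ [BW, WZ]. So the $\iota$quantum Weyl group representation on this lattice is entire in $h$, as is $\mathrm{Mon}_h$ on $V(\lambda)$. By Theorem B and continuity, their characters agree for all $h\in\mathbb C$. Thus at roots of unity the two braid group representations still have the same composition factors.
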